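\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title[Strictly ergodic subshifts and spectral intervals]{Strictly ergodic subshifts with an interval in the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\cA\subset\R$ be finite and let $\Omega\subset\cA^\Z$ be a minimal subshift. Each $\omega\in\Omega$ defines a Schr\"odinger operator
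\[(H_\omega\psi)(n)=\psi(n+1)+\psi(n-1)+\omega_n\psi(n)\]
on $\ell^2(\Z)$, and these operators have a common spectrum $\Sigma(\Omega)$. The minimal subshift $\Omega$ is \emph{aperiodic} if it is infinite, and \emph{strictly ergodic} if it has only one invariant probability measure. Subshifts with both properties are the standard one-dimensional models of quasicrystals (see \cite{survey}). Most of the classical examples are covered by one result:

\begin{thm*}[Damanik--Lenz \cite{DL}]
Let $\Omega$ be minimal and aperiodic. Suppose that for some invariant probability measure, the least measure $\epsilon_n$ of a nonempty cylinder of length $n$ satisfies $\limsup n\epsilon_n>0$. Then $\Sigma(\Omega)$ is a Cantor set of Lebesgue measure zero.
\end{thm*}

The hypothesis is Boshernitzan's criterion for unique ergodicity \cite{bosh}. Does unique ergodicity alone force the spectrum to have measure zero, or at least to be a Cantor set? We show that it forces neither, even on two letters.

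\begin{thm}\label{thm:interval}
There is a set $\Lambda\subset\R$ of Hausdorff dimension zero with the following property. For every $\lambda\notin\Lambda$ and every $h>0$ there is an aperiodic strictly ergodic subshift $\Omega\subset\{0,\lambda\}^\Z$, of topological entropy less than $h$, such that $\Sigma(\Omega)$ contains a nondegenerate interval.
\end{thm}

For positive measure, no alphabet has to be excluded:

\begin{thm}\label{thm:measure}
For every finite $\cA\subset\R$ with at least two elements and every $h>0$ there is an aperiodic strictly ergodic subshift $\Omega\subset\cA^\Z$, of topological entropy less than $h$, such that $\Sigma(\Omega)$ has positive Lebesgue measure.
\end{thm}

We do not know whether one can take $\Lambda=\{0\}$. By Kotani's theorem \cite{kotani}, the Lyapunov exponent in these examples is positive at almost every energy. So the transfer matrices are non-uniformly hyperbolic on a set of energies of positive measure.

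The expectation that zero measure spectrum might be universal among aperiodic strictly ergodic subshifts is recorded in the introduction of \cite{ADZ}. Simon \cite[Conjecture 12.8.2]{simon} conjectured, for orthogonal polynomials on the unit circle, that minimality and aperiodicity would be enough. This was disproved in both settings. The Schr\"odinger version is the closest earlier result to ours:

\begin{thm*}[Avila--Damanik--Zhang \cite{ADZ}]
For every finite $\cA\subset\R$ with at least two elements there is an aperiodic minimal $\Omega\subset\cA^\Z$ such that $\Sigma(\Omega)$ has positive Lebesgue measure.
\end{thm*}

That construction uses high powers of every word at every stage and does not control frequencies. It also gives up some energies at every stage, so it does not produce an interval. To our knowledge, no aperiodic strictly ergodic example of positive measure was known, and no aperiodic minimal example containing an interval.

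Our results hold in Simon's original setting too. Let $\Omega$ be a minimal subshift over a finite subset of the unit disc $\mathbb D$. Write $\Sigma(\Omega)\subset\partial\mathbb D$ for the common essential support of the measures with Verblunsky coefficients $(\omega_n)_{n\ge0}$, $\omega\in\Omega$.

\begin{thm}\label{thm:opuc}
For all distinct $\alpha,\beta\in\mathbb D$ there is an aperiodic strictly ergodic $\Omega\subset\{\alpha,\beta\}^\Z$ such that $\Sigma(\Omega)$ has positive Lebesgue measure. Given $\alpha$ and a diameter of $\mathbb D$, for all $\beta$ on that diameter outside a set of Hausdorff dimension zero, $\Omega$ can be chosen so that $\Sigma(\Omega)$ contains an arc.
\end{thm}

All three theorems come from one statement about analytic families of matrices in $SL_2(\R)$, Theorem \ref{thm:general} below.

We obtain unique ergodicity from the mechanism behind the quantitative Boshernitzan criterion of Chaika and Constantine \cite[Section 4]{CC}. They follow the largest and the smallest frequency of a word through a sequence of Rokhlin towers. The gap between the two shrinks by a definite factor whenever the composition of a definite proportion of each new tower is known. In \cite{CC} this proportion is supplied by Boshernitzan's condition, and the number of towers is bounded. The contraction itself does not depend on the number of towers or on the order in which they are traversed. We use it in the following form, with exponentially many towers, and use the freedom of order to cancel the growth of transfer matrices. The \emph{frequency} of a word $a$ in a word $w$ is its number of occurrences divided by the length $|w|$.

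\begin{prop}\label{prop:ue}
For $i\geq0$ let $\cG_i\subset\cW_i$ be nonempty finite sets of nonempty words over a finite alphabet. Suppose that each word of $\cW_{i+1}$ is a concatenation of factors from $\cW_i$ such that:
\begin{enumerate}
\item for all $w,w'\in\cW_i$, the factor $w$ is somewhere followed directly by the factor $w'$;
\item some collection of the factors, making up at least half of the total length, consists of elements of $\cG_i$ and contains each of them equally often.
\end{enumerate}
Then the frequencies of a word $a$ in any two elements of $\cW_i$ differ by at most $(1+2i|a|)2^{-i}$. The two-sided sequences all of whose finite subwords occur in elements of $\bigcup_i\cW_i$ form a strictly ergodic subshift $Y$. Every $ww'$ with $w,w'\in\cW_i$ occurs in $Y$.
\end{prop}

\subsection{Related results in other settings}

Zero measure spectrum is known for some subshifts that fail Boshernitzan's condition \cite{LQ,GLNS}, and for certain codings of almost every translation of the two-torus \cite{CDFG}. For potentials taking infinitely many values, intervals in the spectrum are known to occur over strictly ergodic systems. This happens for some continuous one-frequency potentials \cite{ADZ} and for analytic multi-frequency potentials at large coupling \cite{GSV}.

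Several of our techniques are borrowed. Strictly ergodic subshifts built from exponentially many words with the same statistics go back to Hahn--Katznelson \cite{HK} and Grillenberger \cite{grill}. Keeping an elliptic word for each energy at each stage is the strategy of \cite{ADZ}. The transversality method (see \cite{solomyak}) was applied to projective actions in \cite{BPS}. Proposition \ref{prop:PS} is a version of the exceptional set estimates of Falconer \cite{falconer} and Peres--Schlag \cite{PS}. Its proof follows their method and is included to keep the paper self-contained. Intersecting large sets of stable and unstable directions is familiar from the study of homoclinic tangencies (see \cite{MY}).

\subsection{Outline of paper}

Section \ref{sec:main} proves Theorem \ref{thm:general} and deduces Theorem \ref{thm:interval}. In Section \ref{sec:blocks} we replace the letters by long blocks whose matrices and parameter derivatives are prescribed. The main step is Proposition \ref{prop:fat} in Section \ref{sec:fat}. It says that \emph{any} large enough set of words in these blocks contracts a set of directions of positive measure, outside a set of parameters of small dimension. The Fourier estimate behind it is proved in Section \ref{sec:abstract}, and the subshift is built in Section \ref{sec:towers}.

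Section \ref{sec:others} proves Theorems \ref{thm:measure} and \ref{thm:opuc}, and Section \ref{sec:ue} proves Proposition \ref{prop:ue}. An appendix contains two standard facts about dense subsemigroups of $SL_2(\R)$.

\section{Proof of Theorem \ref{thm:interval}}\label{sec:main}

\subsection{Setup and an outline of the proof}

Let $G=SL_2(\R)$, with Lie algebra $\mathfrak g$. A matrix $g\in G$ is \emph{elliptic} if $|\tr g|<2$. Let $\cA$ be a finite alphabet, and let $A_a(p)\in G$, $a\in\cA$, depend real-analytically on a parameter $p$ in an open subset of $\R^k$. For a word $w=a_1\cdots a_n$ put $A_w=A_{a_n}\cdots A_{a_1}$. We write $\nabla$ for the gradient in $p$.

We say that $p$ is \emph{uniformly hyperbolic} for a subshift $\Omega$ if there is $c>0$ such that $\|A_w(p)\|\geq ce^{c|w|}$ for all words $w$ occurring in $\Omega$. For the Schr\"odinger matrices
\begin{equation}\label{eq:schr}
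A_a(E)=\begin{pmatrix}E-a&-1\\1&0\end{pmatrix}
\end{equation}
and minimal $\Omega$, Johnson's theorem states that $\R\setminus\Sigma(\Omega)$ is the set of uniformly hyperbolic $E$ (\cite{johnson}; see also \cite[Proposition 3]{ADZ}).

\begin{defin}
The family $\{A_a\}$ is \emph{nondegenerate} at $p_0$ if
\begin{itemize}
\item[(N1)] the matrices $A_w(p_0)$ are dense in $G$, and
\item[(N2)] there are $k$ words $u$, with $A_u(p_0)$ elliptic, whose vectors $\nabla\tr A_u(p_0)$ are linearly independent.
\end{itemize}
\end{defin}

\begin{thm}\label{thm:general}
Let $\{A_a\}$ be nondegenerate at $p_0$ and let $\epsilon>0$. There are an open neighborhood $U$ of $p_0$ and a set $Z\subset U$ of Hausdorff dimension at most $\epsilon$ with the following property. For every nonempty compact $P\subset U\setminus Z$ there is an aperiodic strictly ergodic $\Omega\subset\cA^\Z$, of entropy less than $\epsilon$, for which no $p\in P$ is uniformly hyperbolic.
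\end{thm}

By Lemma \ref{lem:open} there is a nonempty open set $\cO\subset G\times G$ of pairs of matrices of norm less than $2$, each pair generating a dense subsemigroup of $G$. Call a set of words $\cW$ \emph{rich at $p$} if $(A_w(p),A_{w'}(p))\in\cO$ for some $w,w'\in\cW$. This is an open condition on $p$.

We will construct sets $\cW_i$ as in Proposition \ref{prop:ue} that are all rich at every $p\in P$. The subshift then has arbitrarily long words whose matrices have norm less than $2$, which rules out uniform hyperbolicity. The difficulty is that the new words must have prescribed statistics, independent of $p$, and most such words have exponentially large matrices. We will show that pasts with these statistics expand into a set of directions of positive measure, and that futures with these statistics contract a set of directions of positive measure. Richness of $\cW_i$ then provides a connecting word after which some future cancels the growth of some past.

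The group $G$ acts on the space of directions $\PP=\R/\pi\Z$. Put $e(x)=(\cos x,\sin x)$. The derivative of $g\in G$ at $x\in\PP$ is
\[g'(x)=\|ge(x)\|^{-2}\in[\|g\|^{-2},\|g\|^2].\]
An element $X\in\mathfrak g$ induces the vector field $X(x)=\det(e(x),Xe(x))$ on $\PP$. For $X\in\mathfrak g^k$ we get $X(x)\in\R^k$ coordinatewise. The generator of rotations $\Theta=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ has $\Theta(x)\equiv1$.

\subsection{Choosing the blocks}\label{sec:blocks}

The next definition asks that at each point of $\PP$ most maps of a family contract strongly, and that they can be told apart by their values and parameter derivatives.

\begin{defin}
Let $0<\kappa<\frac1{10}$ and $\theta=8^{-1/\kappa^2}$. Let $\{f_b\}_{b\in\cB}$ be $N$ elements of $G$, acting on $\PP$ and depending analytically on $p$ in an open set $U\subset\R^k$. The family is \emph{$\kappa$-spread on $U$} if there are $T,\rho>0$, closed sets $D_b\subset\PP$ and points $\zeta_b\in\PP\times\R^k$ such that for all $p\in U$:
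\begin{itemize}
\item[(S1)] $\rho^\kappa\leq\frac1{12}$, $N\geq\rho^{-(k+1)(1-6\kappa)}$, and the $\zeta_b$ are $\rho^{1-5\kappa}$-separated;
\item[(S2)] each $x\in\PP$ is interior to $D_b$ for all but at most $\theta N$ of the $b$;
\item[(S3)] for all $b$ and $x$, $\rho<f_b'(x)<\rho^{-1}$ and $|T^{-1}\nabla f_b(x)|<\rho^{-\kappa}(1+f_b'(x))$;
\item[(S4)] for $x\in D_b$, $f_b'(x)<\rho^{1-\kappa}$ and the distance from $(f_b(x),T^{-1}\nabla f_b(x))$ to $\zeta_b$ is less than $\rho^{1-\kappa}$.
\end{itemize}
\end{defin}

\begin{prop}\label{prop:blocks}
Let $\{A_a\}$ be nondegenerate at $p_0$, let $0<\kappa<\frac1{10}$ and let $\epsilon>0$. There are an open neighborhood $U$ of $p_0$ and a family $\cB$ of $N$ words, each of length greater than $\epsilon^{-1}\log N$, such that $\cB$ is rich at every $p\in U$ and both $\{A_b\}_{b\in\cB}$ and $\{A_b^{-1}\}_{b\in\cB}$ are $\kappa$-spread on $U$.
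\end{prop}

Let $\mathcal J$ be the set of pairs $(g,D)$, with $g\in G$ and $D$ a $k$-tuple of matrices, for which there are words $w_T$, $T>0$, satisfying
\[\big(A_{w_T}(p_0),\,T^{-1}\nabla A_{w_T}(p_0)\big)\longrightarrow(g,D)\qquad\text{as }T\to\infty.\]
Let $\mathcal C=\{X\in\mathfrak g^k:(I,X)\in\mathcal J\}$.

\begin{lem}\label{lem:cone}
The set $\mathcal C$ is a convex cone with nonempty interior in $\mathfrak g^k$. If $g\in G$ and $0\neq X\in\mathcal C$ then $(g,Xg+gX)\in\mathcal J$, and this pair is realized by words whose lengths tend to infinity.
\end{lem}

\begin{proof}
By the product rule, $\mathcal J$ is closed under $(g,D)(\tilde g,\tilde D)=(g\tilde g,D\tilde g+g\tilde D)$. Replacing $w_T$ by $w_{cT}$ shows that it is closed under $(g,D)\mapsto(g,cD)$ for $c>0$. It contains $(g,0)$ for every $g$: by (N1) take words whose matrices tend to $g$, and run through them slowly as $T\to\infty$. Hence $\mathcal C$ is a convex cone, invariant under simultaneous conjugation by $G$. Also $(I,X)(g,0)(I,X)=(g,Xg+gX)$, and words realizing $(I,X)$ with $X\ne0$ must have lengths tending to infinity.

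It remains to show that $\mathcal C$ spans $\mathfrak g^k$. Let $u$ be one of the words in (N2). Near $p_0$ write $A_u=(\cos\varphi)I+(\sin\varphi)H$, where $\varphi\in(0,\pi)$ and $H\in\mathfrak g$ are smooth in $p$ and $H^2=-I$. Then
\[\nabla(A_u^n)=n(\nabla\varphi)HA_u^n+\sin(n\varphi)\nabla H.\]
The powers of $A_u(p_0)$ return to each neighborhood of $I$ with bounded gaps. So we can choose $n=n(T)$ with $n/T\to1$ and $A_u^n(p_0)\to I$. This gives $\nabla\varphi\otimes H\in\mathcal C$, where we identify $\mathfrak g^k$ with $\R^k\otimes\mathfrak g$. The conjugates of $H$ span $\mathfrak g$, and $\nabla\varphi$ is a nonzero multiple of $\nabla\tr A_u$. So the span of $\mathcal C$ contains $\nabla\tr A_u\otimes\mathfrak g$, and (N2) finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:blocks}]
By scaling a nonzero interior point of $\mathcal C$, we find $X_0$ such that $X_t=X_0+t\otimes\Theta$ lies in $\mathcal C\setminus\{0\}$ for all $t\in[0,1]^k$. Note that $X_t(x)=X_0(x)+t$. Let $M$ be a large integer, and define $\rho$ and $\tau$ by $M=\rho^{-(1-6\kappa)}$ and $\tau=(2\rho)^{-1/2}$. Implied constants below do not depend on $M$.

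\textit{Step 1:} A model family. For $x\in\PP$ let $g_x\in G$ multiply $e(x)$ by $\tau$ and $e(x+\frac\pi2)$ by $\tau^{-1}$. Consider the $M^{k+1}$ pairs
\[(g,X)=(g_x,X_t),\qquad x\in\tfrac{\pi}{M}\Z/\pi\Z,\quad t\in\{\tfrac1M,\tfrac2M,\dots,1\}^k,\]
and two extra pairs $(g^{(1)},X_0)$ and $(g^{(2)},X_0)$ with $(g^{(1)},g^{(2)})\in\cO$. Thus $N=M^{k+1}+2$. To each pair attach the family $e^{q\cdot X}ge^{q\cdot X}$, $q\in\R^k$. Its value and gradient at $q=0$ are $(g,Xg+gX)$, and the gradient of its action at $y\in\PP$ is
\begin{equation}\label{eq:model}
X(gy)+g'(y)X(y).
\end{equation}

We check (S1)--(S4) for this model at $q=0$, with $T=1$. For $b=(x,t)$ put
\[D_b=\{y:\operatorname{dist}(y,x+\tfrac\pi2)\geq\theta/4\},\qquad\zeta_b=(x,X_0(x)+t).\]
For the two extra pairs let $D_b$ be empty and let $\zeta_b$ be far from all the other points. Since $X_0(\cdot)$ is Lipschitz, the $\zeta_b$ are $c/M$-separated for a constant $c>0$. This gives (S1) for large $M$. A given $y$ fails to be interior to $D_b$ for at most $(\frac{\theta M}{2\pi}+1)M^k+2\leq\theta N$ of the $b$, which is (S2). Condition (S3) follows from $\|g\|\leq\tau$ and \eqref{eq:model}. For $y\in D_b$ we have $g_x'(y)=O(\rho)$ and $\operatorname{dist}(g_xy,x)=O(\rho)$. So \eqref{eq:model} equals $X_t(x)+O(\rho)$, and (S4) holds for large $M$.

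The inverse matrices form a model of the same kind, with $g_x^{-1}=g_{x+\pi/2}$ and with $-X_t$ in place of $X_t$. So they too satisfy (S1)--(S4), with their own $D_b$ and $\zeta_b$. Fix such an $M$.

\textit{Step 2:} Realizing the model by words. Conditions (S1) and (S2) do not involve the maps. Conditions (S3) and (S4) are strict inequalities over compact sets of $x$. For $A_b$ and for $A_b^{-1}$, the quantities in them depend continuously on $(A_b,T^{-1}\nabla A_b)$. By Lemma \ref{lem:cone}, for a single large $T$ we can choose $N$ words $b$, as long as we like, for which $(A_b,T^{-1}\nabla A_b)$ at $p_0$ is as close as we like to the corresponding $(g,Xg+gX)$. Then (S3), (S4) and richness hold at $p_0$, and hence on a neighborhood $U$ of $p_0$.
\end{proof}

From now on we regard $\cB$ as an alphabet with $N$ letters. The length of a word over $\cB$ is its number of $\cB$-letters.

\subsection{Estimate on the set of contracted directions}\label{sec:fat}

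Let $\{f_b\}_{b\in\cB}$ be $\kappa$-spread on $U$. For $w=b_1\cdots b_m$ put $f_w=f_{b_1}\circ\cdots\circ f_{b_m}$. For $\cT\subset\cB^m$ and $p\in U$, let $K(\cT,p)$ be the set of $x_0\in\PP$ for which there are $w_1,w_2,\ldots\in\cT$ and $x_1,x_2,\ldots\in\PP$ with
\[x_{i-1}=f_{w_i}(x_i)\quad\text{and}\quad f_{w_i}'(x_i)\leq\tfrac12\qquad\text{for all }i\geq1.\]
A diagonal argument shows that this set is compact.

\begin{prop}\label{prop:fat}
If $m\geq1$ and $\cT\subset\cB^m$ has at least $(N/2)^m$ elements, then $K(\cT,p)$ has positive Lebesgue measure for all $p\in U$ outside a set of Hausdorff dimension at most $8(k+1)\kappa$.
\end{prop}

We reduce this to a statement about iterated function systems. Let $V\subset\R^k$ be a closed ball and $J$ a compact interval. Let $F_u:V\times J\to J$, $u\in\cU$, be finitely many real-analytic maps whose derivatives in the second variable satisfy $0<r\leq F_u'\leq\frac12$. For $\omega=(u_1,u_2,\dots)\in\cU^\N$ let
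\[z_\omega(p)=\lim_{n\to\infty}F_{u_1}\circ\cdots\circ F_{u_n}(x),\]
which does not depend on $x\in J$. For $p$ in a small complex neighborhood of $V$, the $F_u$ are uniform contractions of a fixed complex neighborhood of $J$ into itself. By Cauchy's estimates, each derivative of $z_\omega$ is bounded on $V$ uniformly in $\omega$, and $\omega\mapsto z_\omega$ is continuous into $C^1(V)$.

\begin{prop}\label{prop:PS}
In this setting let $0<s\leq k+1$, and suppose that
\begin{itemize}
\item[(T1)] for $\omega\neq\tilde\omega$, the function $z_\omega-z_{\tilde\omega}$ and its gradient have no common zero in $V$;
\item[(T2)] $|\cU|\,r^s>1$.
\end{itemize}
Then $\{z_\omega(p):\omega\in\cU^\N\}$ has positive Lebesgue measure for all $p$ in the interior of $V$ outside a set of Hausdorff dimension at most $k+1-s$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:fat}]
Since Hausdorff dimension is countably stable, it suffices to work in a small ball about a given $p_1\in U$.

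\textit{Step 1:} Most words contract. Work at the parameter $p_1$. Let $J\subset\PP$ be a closed arc or a point, and let $w=b_1\cdots b_m$. Call the position $j$ \emph{bad} for $(w,J)$ if $f_{b_{j+1}\cdots b_m}(J)$ is not contained in the interior of $D_{b_j}$. Call $w$ \emph{admissible} for $J$ if at most $\kappa^2m$ positions are bad. In that case (S3) and (S4) give, on $J$,
\begin{equation}\label{eq:contract}
f_w'\leq\rho^{(1-\kappa-2\kappa^2)m}\leq\tfrac14 .
\end{equation}

Suppose that $J$ is a point, and choose the letters of $w$ from right to left. By (S2), at each position at most $\theta N$ choices make it bad. Summing over the possible sets of bad positions, the number of inadmissible words in $\cB^m$ is at most
\[2^m\theta^{\kappa^2m}N^m=(N/4)^m\leq\tfrac12|\cT|.\]
A word admissible for a point is admissible for a small arc around that point. By compactness there is therefore $0<\delta<\frac12$ such that, for every closed arc of length $4\delta$, at least half of the words of $\cT$ are admissible.

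\textit{Step 2:} An iterated function system. Take a finite $\delta$-dense subset of $\PP$ as the vertex set of a directed graph, and put $J_y=[y-2\delta,y+2\delta]$ for each vertex $y$. For each $w\in\cT$ admissible for $J_y$, draw one edge labelled $w$ from $y$ to a vertex $\tilde y$ within $\delta$ of $f_w(y)$. By \eqref{eq:contract}, $f_w$ maps $J_y$ into the interior of $J_{\tilde y}$. These inclusions, and those at the positions that are not bad, persist for all $p$ in a closed ball $V\subset U$ about $p_1$. So \eqref{eq:contract} persists too.

Each vertex has at least $|\cT|/2$ outgoing edges, so the adjacency matrix $\mathsf M$ has spectral radius at least $|\cT|/2$. The spectral radius of a nonnegative matrix equals $\limsup_t(\tr\mathsf M^t)^{1/t}$. So there are $t\geq1$ and a vertex $y$ at which at least $(|\cT|/3)^t$ closed paths of length $t$ are based. Put $J=J_y$ and $n=tm$. Writing the labels of such a path from right to left gives a word $u\in\cB^n$ with $f_u(J)\subset J$, and distinct paths give distinct words. Each of these words inherits from its edges a set of at most $\kappa^2n$ bad positions. There are at least $(N/6)^n$ words, so at least $(N/12)^n$ of them have the same set of bad positions. Extend that set $n$-periodically to a set $B$ of positive integers.

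Call a position $j$ \emph{clean} if $|B\cap[j,j+l)|\leq\kappa l$ for all integers $l\geq1$. In particular, a clean position is not in $B$. By the maximal ergodic inequality on $\Z/n\Z$, at most $\kappa n$ positions in each period are not clean. Among our words we can therefore find a set $\cU$ of words that agree at all positions that are not clean, with
\[|\cU|\geq(N^{1-\kappa}/12)^n>\rho^{-ns},\qquad s=(k+1)(1-8\kappa).\]
The second inequality follows from (S1). Identify $J$ with a real interval. The maps $F_u=f_u|_J$, $u\in\cU$, satisfy $\rho^n\leq F_u'\leq\frac12$, so (T2) holds with $r=\rho^n$. By \eqref{eq:contract}, every $z_\omega(p)$ lies in $K(\cT,p)$.

\textit{Step 3:} Transversality. Spell out $\omega\in\cU^\N$ as $b_1b_2\cdots$, and define $y_j(p)$ by $y_0=z_\omega$ and $y_{j-1}=f_{b_j}(y_j)$. Then $y_j\in D_{b_j}$ whenever $j\notin B$. Each $y_j$ is the image of some $z_{\tilde\omega}$ under a composition of at most $n$ of the $f_b$, so the gradients $\nabla y_j$ are bounded.

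Let $j$ be clean. By (S3) and (S4),
\[\pi_l:=\prod_{i=j}^{j+l-1}f'_{b_i}(y_i)\leq\rho^{(1-3\kappa)l}\qquad(l\geq0).\]
Iterating the chain rule gives
\[\nabla y_{j-1}=\sum_{l\geq0}\pi_l\,(\nabla f_{b_{j+l}})(y_{j+l}).\]
By (S3), the terms with $l\geq1$ contribute at most
\[T\rho^{-\kappa}\sum_{l\geq1}(\pi_l+\pi_{l+1})\leq4T\rho^{1-4\kappa}.\]
Applying (S4) to the term $l=0$, we find that $(y_{j-1},T^{-1}\nabla y_{j-1})$ is within $5\rho^{1-4\kappa}$ of $\zeta_{b_j}$.

Now let $\tilde\omega\neq\omega$, with corresponding $\tilde b_j$ and $\tilde y_j$, and let $j$ be the first position with $b_j\neq\tilde b_j$. It is clean, by the choice of $\cU$. By (S1), the points $\zeta_{b_j}$ and $\zeta_{\tilde b_j}$ are at least $12\rho^{1-4\kappa}$ apart. So at no $p\in V$ do $y_{j-1}$ and $\tilde y_{j-1}$ have both the same value and the same gradient. They are obtained from $z_\omega$ and $z_{\tilde\omega}$ by applying the same family of maps $f_{b_1\cdots b_{j-1}}^{-1}$, so (T1) follows. Proposition \ref{prop:PS} now gives the result, since $k+1-s=8(k+1)\kappa$.
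\end{proof}

\subsection{Abstract setting: Proof of Proposition \ref{prop:PS}}\label{sec:abstract}

Fix a compact set $V'$ in the interior of $V$, and a smooth $\chi\geq0$ that is supported in the interior of $V$ and equals $1$ on $V'$. Fix a smooth $\psi\geq0$ that is supported in $[\frac12,3]$ and equals $1$ on $[1,2]$. Put $\phi(t)=\int\psi(\eta)e^{i\eta t}d\eta$. Since $\psi$ vanishes near $0$, the function $\phi$ is the $(k+1)$-st derivative of a Schwartz function $\phi_0$.

\begin{lem}\label{lem:osc}
Suppose that the longest common prefix of $\omega,\tilde\omega\in\cU^\N$ has $j$ symbols. Let $\Delta=z_\omega-z_{\tilde\omega}$ and let $a$ be a smooth function on $V$. Then for $R\geq1$,
\[\Big|\int\chi(p)a(p)\phi(R\Delta(p))\,dp\Big|\leq C\|a\|_{C^{k+1}}(j+1)^C(Rr^j)^{-s},\]
where $C$ does not depend on $\omega,\tilde\omega,j,a$ or $R$.
\end{lem}

\begin{proof}
The integral is $O(\|a\|_\infty)$ and $s\leq k+1$, so it suffices to prove the bound with $k+1$ in place of $s$. Let $S$ be the shift. Write $\Delta=QD$, where $D=z_{S^j\omega}-z_{S^j\tilde\omega}$ and
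\[Q=\prod_{i=1}^j\int_0^1F_{u_i}'\big(tz_{S^i\omega}+(1-t)z_{S^i\tilde\omega}\big)\,dt.\]
Then $Q\geq r^j$, and each derivative of $\log Q$ is $O(j)$. The pairs of sequences with different first symbols form a compact set. So (T1) gives $|D|+|\nabla D|\geq c$ on $V$, for a uniform $c>0$.

We have $\nabla\Delta=Qv$ with $v=\nabla D+D\nabla\log Q$. For a small uniform $c_1>0$ it follows that $|v|\geq c/2$ wherever $|D|\leq2c_1/(j+1)$. Use a fixed smooth cutoff function of $(j+1)D$ to split the integral into two parts, supported in $\{|D|\geq c_1/(j+1)\}$ and $\{|D|\leq2c_1/(j+1)\}$ respectively.

In the first part $|R\Delta|\geq c_1Rr^j/(j+1)$, and the decay of $\phi$ gives the bound. In the second part consider the vector field $W=Q^{-1}v/|v|^2$. It satisfies $W\cdot\nabla\Delta=1$, so
\[\phi(R\Delta)=(R^{-1}W\cdot\nabla)^{k+1}\big[\phi_0(R\Delta)\big].\]
The field $W$ and its derivatives up to order $k+1$ are bounded by $C(j+1)^Cr^{-j}$ there, and those of the cutoff by $C(j+1)^C$. Integrating by parts $k+1$ times gives the bound.
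\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:PS}]
Let $\mu$ be the uniform Bernoulli measure on $\cU^\N$, and let $\Phi(p,\xi)=\int e^{i\xi z_\omega(p)}d\mu(\omega)$.

\textit{Step 1:} We claim that for every multi-index $\alpha$ and all $R\geq1$,
\begin{equation}\label{eq:energy}
\int_{V'}\int_R^{2R}|\partial_p^\alpha\Phi(p,\xi)|^2\,d\xi\,dp\leq C_\alpha R^{2|\alpha|+1-s}.
\end{equation}
The function $\partial^\alpha_p\Phi$ is a finite sum of terms $\xi^l\int a_\omega(p)e^{i\xi z_\omega(p)}d\mu$ with $l\leq|\alpha|$, where the $a_\omega$ are bounded in $C^{k+1}$. Expanding the square,
\begin{multline*}
\iint\chi(p)\psi(\xi/R)\Big|\int a_\omega e^{i\xi z_\omega}d\mu\Big|^2d\xi\,dp\\
=R\iint\Big(\int\chi\,a_\omega\overline{a_{\tilde\omega}}\,\phi\big(R(z_\omega-z_{\tilde\omega})\big)\,dp\Big)d\mu(\omega)\,d\mu(\tilde\omega).
\end{multline*}
The pairs that share a prefix of $j$ symbols have measure $|\cU|^{-j}$. By Lemma \ref{lem:osc}, the right side is at most
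\[CR^{1-s}\sum_{j\geq0}(j+1)^C(|\cU|r^s)^{-j}.\]
This series converges by (T2), which proves \eqref{eq:energy}.

\textit{Step 2:} Let $\mathcal Q_R$ be the set of cubes of the grid of side $1/R$ that lie in $V'$. On each $\mathsf q\in\mathcal Q_R$, the Sobolev inequality gives
\[\sup_{p\in\mathsf q}|\Phi(p,\xi)|^2\leq CR^k\sum_{|\alpha|\leq k}R^{-2|\alpha|}\int_{\mathsf q}|\partial^\alpha_p\Phi(p,\xi)|^2dp.\]
Together with \eqref{eq:energy} this yields
\[\sum_{\mathsf q\in\mathcal Q_R}\ \sup_{p\in\mathsf q}\int_R^{2R}|\Phi(p,\xi)|^2d\xi\leq CR^{k+1-s}.\]
Given $\eta>0$, at most $CR^{k+1-s+\eta}$ of these cubes contain a point $p$ with $\int_R^{2R}|\Phi(p,\xi)|^2d\xi\geq R^{-\eta}$. The set of points that lie in such a cube for infinitely many $R=2^l$ has Hausdorff dimension at most $k+1-s+\eta$. For every other $p$ interior to $V'$ we have $\Phi(p,\cdot)\in L^2(\R)$. The distribution of $z_\omega(p)$ is then absolutely continuous, so its support has positive measure. Let $\eta\to0$, and let $V'$ exhaust the interior of $V$.
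\end{proof}

\subsection{Building the towers}\label{sec:towers}

Let $\{A_a\}$, $p_0$ and $\epsilon$ be as in Theorem \ref{thm:general}. Fix $0<\kappa<\frac1{10}$ with $8(k+1)\kappa\leq\epsilon$, and take $\cB$ and $U$ from Proposition \ref{prop:blocks}.

For $\cT\subset\cB^m$, let $K^+(\cT,p)$ be the set $K(\cT,p)$ for the family $\{A_b^{-1}\}$. Let $K^-(\cT,p)$ be the corresponding set for the family $\{A_b\}$ and the reversals of the words of $\cT$. Thus $K^+$ is defined by the maps $A_w^{-1}$, and $K^-$ by the maps $A_w$, with $w\in\cT$.

Let $Z$ be the set of $p\in U$ such that $K^+(\cT,p)$ or $K^-(\cT,p)$ is null for some $m\geq1$ and some $\cT\subset\cB^m$ with $|\cT|\geq(N/2)^m$. There are countably many such $\cT$. So $Z$ has Hausdorff dimension at most $\epsilon$, by Proposition \ref{prop:fat}.

\begin{lem}\label{lem:cancel}
Let $p\in U\setminus Z$, let $\cW$ be a set of words over $\cB$ that is rich at $p$, and let $\cT\subset\cB^m$ satisfy $|\cT|\geq(N/2)^m$. Then there are a concatenation $c$ of words of $\cW$ and a constant $C$ such that $\|A_{vcw}(p)\|\leq C$ for arbitrarily long words $vcw$ in which $v$ and $w$ are concatenations of words of $\cT$.
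\end{lem}

\begin{proof}
Both sets $K^\pm=K^\pm(\cT,p)$ have positive measure. The function $g\mapsto\Leb(gK^-\cap K^+)$ is continuous on $G$, and its average over the rotations is positive. Since $\cW$ generates a dense semigroup, there are a concatenation $c$ of words of $\cW$ and a point $x_0\in K^-$ with $y_0:=A_cx_0\in K^+$. By the definition of $K^\pm$, there are $v_i,w_i\in\cT$ and $x_i,y_i\in\PP$ such that
\begin{align*}
A_{v_i}x_i&=x_{i-1},&\|A_{v_i}e(x_i)\|&\geq\sqrt2,\\
A_{w_i}y_{i-1}&=y_i,&\|A_{w_i}e(y_{i-1})\|&\leq1/\sqrt2 .
\end{align*}
Let $C_0$ bound the norms of $A_c$ and of the $A_w$, $w\in\cT$.

Fix a large $n$. Apply to the vector $e(x_n)$ the matrices of $v_n,\dots,v_1,c,w_1,w_2,\dots$ in this order, and let $t_0=1,t_1,t_2,\dots$ be the norms of the successive vectors. They increase by a factor of at least $\sqrt2$ at each of the first $n$ steps, so $t_{n+1}>1$ if $n$ is large. From then on they decrease by a factor of at least $\sqrt2$ at each step. Stop at the first $L>n+1$ with $t_L\leq1$. Then $t_L\geq C_0^{-1}$, and summing two geometric series gives
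\[\sum_{i=0}^Lt_i^{-2}\leq2+2C_0^2.\]

Complete the direction of each of these vectors to a positively oriented orthonormal frame. In these frames the $i$-th matrix is
\[\begin{pmatrix}t_i/t_{i-1}&\beta_i\\0&t_{i-1}/t_i\end{pmatrix},\qquad|\beta_i|\leq C_0.\]
The product of the first $L$ matrices has diagonal entries $t_L^{\pm1}$ and upper right entry $t_L\sum_{i=1}^L\beta_i/(t_{i-1}t_i)$. All three are bounded independently of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $P\subset U\setminus Z$ be nonempty and compact. We construct finite sets $\cG_i\subset\cW_i$ of words over $\cB$ that satisfy the hypotheses of Proposition \ref{prop:ue} and also the following:
\begin{itemize}
\item[(a)] $\cG_i\subset\cB^{m_i}$ for some $m_i$, and $|\cG_i|>(N/2)^{m_i}$;
\item[(b)] $\cW_i$ is rich at every $p\in P$.
\end{itemize}
Start with $\cG_0=\cW_0=\cB$. Suppose that $\cG_i$ and $\cW_i$ are given, and let $\ell$ be the concatenation of all the words $ww'$ with $w,w'\in\cW_i$.

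\textit{Step 1:} The set $\cG_{i+1}$. For $t\geq1$, let $\cT$ be the set of concatenations of words of $\cG_i$ that use each of them exactly $t$ times. These words have length $m=t|\cG_i|m_i$. By Stirling's formula, $|\cT|^{1/m}\to|\cG_i|^{1/m_i}>N/2$ as $t\to\infty$. Fix $t$ so large that $m\geq|\ell|$ and $|\cT|>(N/2)^{m+|\ell|}$. Put $\cG_{i+1}=\{w\ell:w\in\cT\}$. Then (a) holds, and the words of $\cG_{i+1}$ satisfy (1) and (2) of Proposition \ref{prop:ue}.

\textit{Step 2:} The set $\cW_{i+1}$. Fix $p\in P$ and apply Lemma \ref{lem:cancel} to $\cW_i$ and $\cT$. Along a sequence of words $vcw$ with lengths tending to infinity, $A_{vcw}(p)$ converges to some $g\in G$. By (b), there are concatenations $c_1,c_2$ of words of $\cW_i$ such that, at $p$,
\[(A_{c_1}A_\ell\,g,\ A_{c_2}A_\ell\,g)\in\cO.\]
Far enough along the sequence, the set $\{vcw\ell c_1,\,vcw\ell c_2\}$ is rich at $p$, and $v$ and $w$ together make up at least half of each of its two words. These two words then satisfy (1) and (2), and the set remains rich on a neighborhood of $p$. Finitely many such neighborhoods cover $P$. Let $\cW_{i+1}$ consist of $\cG_{i+1}$ and the corresponding finitely many pairs of words. Then (b) holds.

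\textit{Step 3:} The subshift. Proposition \ref{prop:ue} gives a strictly ergodic $Y\subset\cB^\Z$. Let $\Omega\subset\cA^\Z$ consist of all shifts of the sequences obtained by spelling out points of $Y$ in the alphabet $\cA$. It is a topological factor of the tower over $Y$ whose height is the $\cA$-length of the block at the origin, so it is strictly ergodic. Each of the $N$ blocks has $\cA$-length greater than $\epsilon^{-1}\log N$, so the entropy of $\Omega$ is less than $\epsilon$. By (b), for each $p\in P$ there are arbitrarily long words $w$ occurring in $\Omega$ with $\|A_w(p)\|<2$. So $p$ is not uniformly hyperbolic.

Finally, suppose that $\Omega$ is a periodic orbit of least period $q$. A subword of length at least $q$ then determines its own position modulo $q$. Take $i$ so large that all words of $\cW_i$ have $\cA$-length at least $q$. Since $ww$ and $ww'$ occur in $\Omega$ for all $w,w'\in\cW_i$, these words have $\cA$-lengths divisible by $q$ and begin at the same position modulo $q$. So they are all powers of one word over $\cA$, and their matrices commute. This contradicts (b).
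\end{proof}

To apply Theorem \ref{thm:general} we need a test for nondegeneracy.

\begin{lem}\label{lem:two}
Let $B_0(E)$ and $B_1(E,\lambda)$ be analytic families in $G$. Suppose that at $(E_0,\lambda_0)$ the matrix $B_0$ is elliptic of infinite order, $\partial_E\tr B_0\neq0$, and the powers of $B_1B_0^{-1}$ are unbounded. Then the one-parameter family obtained by fixing $\lambda=\lambda_0$ is nondegenerate at $E_0$. If also $\partial_\lambda\tr B_1\neq0$ at $(E_0,\lambda_0)$, then the two-parameter family is nondegenerate there.
\end{lem}

\begin{proof}
The positive powers of $B_0$ are dense in a conjugate $\Gamma_0$ of $SO(2)$, and $B_1\notin\Gamma_0$. So (N1) follows from Lemma \ref{lem:circle}. With one parameter, $B_0$ itself gives (N2).

With two parameters, consider the analytic functions $\gamma\mapsto\tr(\gamma B_1)$ and $\gamma\mapsto\tr(\gamma\,\partial_\lambda B_1)$ on the circle $\Gamma_0$. The first changes sign under $\gamma\mapsto-\gamma$, so it has a zero. The second is nonzero at $I$, so it has only finitely many zeros. Hence for some $n\geq1$ the matrix $B_0^nB_1$ is elliptic and $\partial_\lambda\tr(B_0^nB_1)\neq0$. Since $B_0$ does not depend on $\lambda$, the matrices $B_0$ and $B_0^nB_1$ give (N2).
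\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:interval}]
Let $B_0$ and $B_1$ be the matrices \eqref{eq:schr} with $a=0$ and $a=\lambda$. Then
\[\tr B_0=E,\qquad\tr B_1=E-\lambda,\qquad B_1B_0^{-1}=\begin{pmatrix}1&-\lambda\\0&1\end{pmatrix}.\]
So Lemma \ref{lem:two} applies at $(E_0,\lambda_0)$ whenever $\lambda_0\neq0$ and $E_0=2\cos\varphi$ with $\varphi/\pi$ irrational.

Fix $h>0$, and let $\Lambda_h$ be the set of $\lambda$ for which there is no subshift as in the theorem. Let $0<\epsilon<h$ and $\lambda_0\neq0$, and take $U$ and $Z$ from Theorem \ref{thm:general}. Choose a closed rectangle $I_1\times I_2\subset U$ with $(E_0,\lambda_0)$ in its interior. If $\lambda\in I_2\setminus\{0\}$ is not in the projection of $Z$ to the $\lambda$-axis, we may take $P=I_1\times\{\lambda\}$. By Johnson's theorem, the resulting subshift has $I_1\subset\Sigma(\Omega)$. So $\Lambda_h\cap I_2$ has Hausdorff dimension at most $\epsilon$.

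Countably many of the intervals $I_2$ cover $\R\setminus\{0\}$, and $\epsilon$ is arbitrary. Hence $\Lambda_h$ has dimension zero. Take $\Lambda=\bigcup_{n\geq1}\Lambda_{1/n}$.
\end{proof}

\section{Proof of Theorems \ref{thm:measure} and \ref{thm:opuc}}\label{sec:others}

\subsection{A fixed alphabet}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
Adding a constant to the potential translates the spectrum, so we may assume that $\cA$ contains $0$ and some $\lambda\neq0$. By Lemma \ref{lem:two} and the computation above, the matrices of these two letters form a one-parameter family in $E$ that is nondegenerate at some $E_0$. Apply Theorem \ref{thm:general} with $k=1$ and $\epsilon<\min\{h,1\}$. The set $Z$ is null, so $U\setminus Z$ contains a compact set $P$ of positive measure. By Johnson's theorem, the resulting subshift has $P\subset\Sigma(\Omega)$.
\end{proof}

\subsection{Verblunsky coefficients}

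For $\alpha\in\mathbb D$ and $E\in\R$, the Szeg\H{o} matrix at $z=e^{iE}$, normalized to have determinant one, is
\[A_\alpha(E)=M_\alpha\begin{pmatrix}e^{iE/2}&0\\0&e^{-iE/2}\end{pmatrix},\qquad M_\alpha=\frac1{\sqrt{1-|\alpha|^2}}\begin{pmatrix}1&-\bar\alpha\\-\alpha&1\end{pmatrix}.\]
It lies in $SU(1,1)$, which a fixed unitary matrix conjugates to $G$. The analogue of Johnson's theorem holds here: for strictly ergodic $\Omega$, the point $e^{iE}$ lies outside $\Sigma(\Omega)$ if and only if $E$ is uniformly hyperbolic \cite{DLszego,DFLY}.

\begin{proof}[Proof of Theorem \ref{thm:opuc}]
We have $\tr A_\alpha(E)=2(1-|\alpha|^2)^{-1/2}\cos(E/2)$. Choose $E_0\neq\pi$ near $\pi$ such that $A_\alpha(E_0)$ is elliptic of infinite order. The $E$-derivative of the trace is nonzero there.

For $\beta\neq\alpha$, the matrix $A_\beta A_\alpha^{-1}=M_\beta M_\alpha^{-1}$ is a product of two positive definite matrices, so it is diagonalizable with positive eigenvalues. It has determinant one and is not the identity, so its powers are unbounded. Thus the first part of Lemma \ref{lem:two} applies, and the first assertion follows as in the proof of Theorem \ref{thm:measure}.

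For the second assertion, parametrize the diameter by $\beta=\lambda\eta$, where $|\eta|=1$ and $-1<\lambda<1$. Then
\[\partial_\lambda\tr A_{\lambda\eta}(E_0)=2\lambda(1-\lambda^2)^{-3/2}\cos(E_0/2).\]
So the two-parameter family is nondegenerate at $(E_0,\lambda_0)$ unless $\lambda_0\eta\in\{0,\alpha\}$. The covering argument in the proof of Theorem \ref{thm:interval} now applies.
\end{proof}

\section{A quantitative criterion for strict ergodicity}\label{sec:ue}

As in \cite[Section 4]{CC}, we compare the extreme frequencies at consecutive levels.

\begin{proof}[Proof of Proposition \ref{prop:ue}]
By (1), each word of $\cW_{i+1}$ has at least two factors. So the words of $\cW_i$ have length at least $2^i$, and $Y$ is nonempty by compactness. For fixed $i$, any long enough subword of a point of $Y$ lies inside a word of some $\cW_j$ with $j>i$. Apart from a prefix and a suffix of bounded length, it is therefore a concatenation of words of $\cW_i$.

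In particular, complete words of $\cW_{i+1}$ occur with bounded gaps in every point of $Y$. By (1), so does each $ww'$ with $w,w'\in\cW_i$. Every word that occurs in $Y$ lies in some such $w$, so $Y$ is minimal.

Fix a word $a$. Let $\Xi_i$ and $\xi_i$ be its largest and smallest frequencies among the words of $\cW_i$. Let $\gamma_i\in[\xi_i,\Xi_i]$ be the total number of its occurrences in the words of $\cG_i$, divided by their total length.

Consider $w\in\cW_{i+1}$. The factors singled out in (2) fill at least half of $w$, and $a$ has overall frequency $\gamma_i$ in them. In each remaining factor its frequency is between $\xi_i$ and $\Xi_i$. At most $|a|2^{-i}|w|$ occurrences cross a boundary between factors. So the frequency of $a$ in $w$ lies between
\[\tfrac12(\gamma_i+\xi_i)\qquad\text{and}\qquad\tfrac12(\gamma_i+\Xi_i)+|a|2^{-i}.\]
Hence
\[\Xi_{i+1}-\xi_{i+1}\leq\tfrac12(\Xi_i-\xi_i)+|a|2^{-i}.\]
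Since $\Xi_0-\xi_0\leq1$, induction gives $\Xi_i-\xi_i\leq(1+2i|a|)2^{-i}$.

By the first paragraph, every invariant probability measure on $Y$ gives the cylinder of $a$ a mass in $[\xi_i,\Xi_i+|a|2^{-i}]$, for every $i$. The lengths of these intervals tend to zero, so there is only one such measure.
\end{proof}

\appendix
\section{Dense subsemigroups of $SL_2(\R)$}

\begin{lem}\label{lem:open}
There is a nonempty open set $\cO\subset G\times G$ such that every $(g,h)\in\cO$ satisfies $\|g\|,\|h\|<2$ and generates a dense subsemigroup of $G$.
\end{lem}

\begin{proof}
Let $\cO$ be the set of non-commuting pairs of elliptic matrices of norm less than $2$ with
\[|(\tr g)^2-4|+|\tr(ghg^{-1}h^{-1})-2|<1.\]
It is open, and it contains pairs of small rotations about distinct points of the hyperbolic plane.

Let $(g,h)\in\cO$, and let $\Gamma$ be the closure of the semigroup they generate. The inverse of an elliptic matrix is a limit of its positive powers, so $\Gamma$ is a group. The matrices $g$ and $h$ have different fixed points in the hyperbolic plane, and $g$ rotates that plane by a nonzero angle of absolute value less than $\pi/3$. So they generate a non-elementary group. J\o rgensen's inequality \cite{jorgensen} says that the displayed quantity is at least $1$ for the generators of a discrete non-elementary group. Hence $\Gamma$ is not discrete.

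The Lie algebra of $\Gamma$ is thus a nonzero subspace of $\mathfrak g$ invariant under $\operatorname{Ad}g$ and $\operatorname{Ad}h$. The only nonzero proper subspaces invariant under $\operatorname{Ad}g$ are its fixed line and the complement of that line for the Killing form. If $\operatorname{Ad}h$ preserved either, $h$ would fix the fixed point of $g$. So the Lie algebra is $\mathfrak g$, and $\Gamma=G$.
\end{proof}

\begin{lem}\label{lem:circle}
If a closed subsemigroup of $G$ contains a conjugate $\Gamma_0$ of $SO(2)$ and an element $g\notin\Gamma_0$, then it equals $G$.
\end{lem}

\begin{proof}
We may assume that $\Gamma_0=SO(2)$. The semigroup is then a union of double cosets of $SO(2)$, and these are the level sets of the norm. It contains the positive diagonal matrix $d=\operatorname{diag}(\|g\|,\|g\|^{-1})$, where $\|g\|>1$. As $\gamma$ runs over $SO(2)$, the norm of $d^n\gamma d^n$ takes every value in $[1,\|g\|^{2n}]$. Let $n\to\infty$.
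\end{proof}

\end{document}
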